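\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{poc}{\begin{proof}[Proof of claim]}{\end{proof}}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\numberwithin{equation}{section}

\title{A cube-root bound for sumsets and shifted product sets in multiplicative subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cochrane recently proved that the Paley graph of prime order $p$ has clique number $O(p^{2/5})$. In this paper, we lower the bound to $O(p^{1/3}(\log p)^{8/3})$. More generally, we show that if a proper multiplicative subgroup of $\F_p$ of order $t$ contains $A+B$ or $AB+\lambda$, where $\lambda\ne0$ and $|A|\ge|B|\ge C(\log t)^5$, then $|A|^2|B|\le Ct(\log t)^8$. The proof tolerates exceptional pairs, and gives a logarithmic saving in bilinear character sums over arbitrary sets of size $p^{1/3+\varepsilon}$. As applications, we show that no nonzero shift of a large proper subgroup of $\F_p^*$ is a product set, and that Diophantine tuples with property $D(n)$ have at most $(\log|n|)^{1/2+o(1)}$ elements.
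\end{abstract}

\maketitle

\section{Introduction}

Throughout, $p$ is a prime, $\F_p^*=\F_p\setminus\{0\}$, and $\cR_p$ is the group of nonzero squares in $\F_p$. For subsets $A,B$ of a field, $A+B$ and $AB$ denote their sumset and product set. Implied constants are absolute.

Multiplicative subgroups are expected to have very little additive structure. S\'ark\"ozy \cite{S12,S14} conjectured that, for large $p$, the set $\cR_p$ is not a nontrivial sumset and its nonzero shifts are not nontrivial product sets. The additive conjecture was proved by Kalmynin \cite{Kal} and extended to all proper subgroups of $\F_p^*$ by Rudnev and Tyrrell \cite{RT}; see also \cite{CYY}. Kim, Yip, and Yoo \cite{KYY26} proved the multiplicative conjecture for shifts that lie in the subgroup. Behind these problems lies a more basic question: how large can a sumset \emph{inside} a subgroup be? The expected answer is the following folklore conjecture, recorded in \cite{HP}.

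\begin{conjecture}\label{conj}
Let $\varepsilon>0$ and let $p$ be large in terms of $\varepsilon$. There are no sets $A,B\subseteq\F_p$ with $|A|,|B|\ge p^\varepsilon$ and $A+B\subseteq\cR_p\cup\{0\}$.
\end{conjecture}

For $p\equiv1\pmod4$, let $\omega_p$ be the clique number of the Paley graph, that is, the largest size of a set $A\subseteq\F_p$ with $A-A\subseteq\cR_p\cup\{0\}$. Conjecture~\ref{conj} implies $\omega_p=p^{o(1)}$, while the classical bound is $\omega_p\le\sqrt p$. The decomposition results above all start from the polynomial that Hanson and Petridis constructed, by Stepanov's method \cite{Ste}, to prove the next theorem.

\begin{theorem}[Hanson and Petridis \cite{HP}]
Let $G$ be a proper subgroup of $\F_p^*$. If $A+B\subseteq G\cup\{0\}$, then $|A||B|\le|G|+|(-A)\cap B|$.
\end{theorem}

This gives $\omega_p\le\sqrt{p/2}+1$. A version for $AB+\lambda$ was proved in \cite{KYY}, and Kunisky \cite{Kun} obtained $\omega_p\le0.583\sqrt p$ for large $p$. Very recently, Cochrane passed the square-root barrier.

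\begin{theorem}[Cochrane \cite{Coc}]\label{thm:Coc}
Let $G$ be a proper subgroup of $\F_p^*$. If $A+B\subseteq G\cup\{0\}$, then $\min\{|A|,|B|\}<10|G|^{2/5}$.
\end{theorem}

Our first main result replaces $2/5$ by $1/3$. It also covers very unbalanced sets and shifted product sets.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $G$ be a proper subgroup of $\F_p^*$ of order $t\ge2$, let $\lambda\in\F_p^*$, and let $A,B\subseteq\F_p$ satisfy $|A|\ge|B|\ge C(\log t)^5$. If $A+B\subseteq G\cup\{0\}$ or $AB+\lambda\subseteq G\cup\{0\}$, then
\[
|A|^2|B|\le Ct(\log t)^8.
\]
\end{theorem}

Thus Conjecture~\ref{conj} holds for every $\varepsilon>1/3$. Taking $B=-A$ gives the following.

\begin{corollary}\label{cor:clique}
For primes $p\equiv1\pmod4$, we have $\omega_p\ll p^{1/3}(\log p)^{8/3}$.
\end{corollary}

We deduce Theorem~\ref{thm:main} from our second main result. It says that the matrix $((a+b)^t)$ is quantitatively far from every matrix of rank one with nonzero entries.

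\begin{theorem}\label{thm:robust}
There is an absolute constant $C_0$ with the following property. Let $t\ge1$ be an integer and let $\F$ be a field of characteristic $0$ or $p>2t$. Let $A,B\subseteq\F$ be finite and nonempty, put $\ell=\log\bigl(3+\frac{t}{|A||B|}\bigr)$, and suppose that
\begin{equation}\label{eq:sizes}
|A|\ge|B|\ge C_0\ell^5\qquad\text{and}\qquad |A|^2|B|\ge C_0\ell^8t.
\end{equation}
Then for all $f\colon A\to\F^*$ and $g\colon B\to\F^*$, we have $(a+b)^t\ne f(a)g(b)$ for at least $|A||B|/(C_0\ell^5)$ pairs $(a,b)\in A\times B$.
\end{theorem}

Some condition on the characteristic is needed, as $t=p-1$ and $A=B=\F_p$ show. Some lower bound on $|B|$ is needed too, since we may take $B=\{0\}$ and let $A$ be the group of $t$-th roots of unity.

Next, we turn to character sums. For arbitrary sets, Vinogradov's bound $\sqrt{p|A||B|}$ for $\sum_{a,b}\chi(a+b)$ is nontrivial when $|A||B|>p$, and Karatsuba \cite{Kar} obtained a power saving when $|A|>p^{1/2+\varepsilon}$ and $|B|>p^\varepsilon$. For sets of size a little below $\sqrt p$, cancellation is known under structural assumptions; see for example \cite{Cha}. Theorem~\ref{thm:Coc} shows that the sum is strictly smaller than $|A||B|$ when $|A|,|B|\ge10p^{2/5}$. We obtain an explicit saving in a wider range.

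\begin{corollary}\label{cor:char}
Let $\chi$ be a multiplicative character of $\F_p$ of order $d\ge2$, and put $t=(p-1)/d$. If $A,B\subseteq\F_p$ satisfy \eqref{eq:sizes} and $\theta_a,\phi_b$ are complex $d$-th roots of unity, then
\[
\Bigl|\sum_{a\in A}\sum_{b\in B}\theta_a\phi_b\,\chi(a+b)\Bigr|\le\Bigl(1-\frac{2}{C_0d^2\ell^5}\Bigr)|A||B|.
\]
\end{corollary}

For the Legendre symbol and large $p$, the proportion saved is $\gg(\log p)^{-5}$ when $|A|,|B|\ge p^{1/3+\varepsilon}$. If $|A|,|B|\ge\eta\sqrt p$ for a fixed $\eta>0$, however small, then $\ell$ is bounded and a positive constant proportion is saved. We do not obtain a bound $o(|A||B|)$, and Conjecture~\ref{conj} remains open for $\varepsilon\le1/3$.

Finally, we give two applications. The first concerns the shifts left open in \cite{KYY26}, for which Yoo \cite{Yoo} settled an extremal case. It is uniform in the index of the subgroup. The examples over $\F_{11}$ and $\F_{19}$ in \cite{KYY26} show that small subgroups must be excluded.

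\begin{theorem}\label{thm:irred}
There is an absolute constant $t_0$ such that, for every proper subgroup $G$ of $\F_p^*$ with $|G|\ge t_0$ and every $\lambda\in\F_p^*$, there are no sets $A,B\subseteq\F_p$ with $|A|,|B|\ge2$ and $AB=(G-\lambda)\setminus\{0\}$.
\end{theorem}

A set of positive integers has \emph{property $D(n)$} if $ab+n$ is a perfect square for all distinct elements $a,b$. Dujella \cite{Duj04} proved that such a set has $O(\log|n|)$ elements for $|n|\ge2$; see \cite{Yip} for a better constant.

\begin{theorem}\label{thm:dioph}
If $|n|\ge16$, then every set with property $D(n)$ has $O\bigl((\log|n|)^{1/2}(\log\log|n|)^4\bigr)$ elements.
\end{theorem}

Our proof of Theorem~\ref{thm:robust} builds on Cochrane's argument \cite{Coc}. He multiplies the Taylor coefficients of $((x+u_1)(x+u_2))^{-t}$ by monomials in $u_1,u_2$, and observes that a differential identity keeps their span small. This forces a relation on $B\times B$. He generates further relations by differentiating and multiplying, and excludes them by an analysis at the poles and a Wronskian. We use all of these ideas, with $k$ variables in place of two, where $k$ may be as large as a multiple of $\log t$.

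With multipliers of degree less than $e$ and $J$ derivatives, a relation is forced once $|A|$ exceeds a constant times $k^2J/e+kt/J$. For $k=2$, Cochrane can exclude it only when $eJ\ll|B|^2$, which leads to the exponent $2/5$. Our main new ingredient, Proposition~\ref{prop:rank}, allows $e$ to be $|B|/k^{O(1)}$ while $J$ grows exponentially with $k$. It is proved by induction on the number of variables, using differential operators with vector coefficients, and each step loses only a proportion $O(1/k)$ of the rank. We also force the relation by a determinant, which allows exceptional pairs to be absorbed into the multipliers.

\subsection*{Organization of the paper}
Section~\ref{sec:rank} contains the rank estimate, and Section~\ref{sec:robust} the proof of Theorem~\ref{thm:robust}. In Section~\ref{sec:main}, we deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:char}. Section~\ref{sec:apps} treats the two applications.

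\section{A rank estimate for derivatives on a grid}\label{sec:rank}

In this section and the next, $t\ge1$ is an integer and $\F$ has characteristic $0$ or $p>2t$. In particular, the integers $1,\dots,2t$ are nonzero in $\F$. After a field extension, we may assume that $\F$ is infinite. Put $\K=\F(x)$ and $\partial=d/dx$. Let $u_1,\dots,u_k$ be further indeterminates, constant with respect to $\partial$, and set
\[
\Pi=\prod_{i=1}^k(x-u_i),\qquad w=\Pi^{-t}.
\]
We will use the fact that
\begin{equation}\label{eq:degree}
\Pi^{t+J}\partial^jw\ \text{ is a polynomial of degree at most $kJ$ in $x$}\qquad(0\le j\le J).
\end{equation}
Let $\cP(e_1,\dots,e_k)$ be the $\K$-space of polynomials in $u_1,\dots,u_k$ of degree less than $e_i$ in $u_i$, and define
\[
\cV(e_1,\dots,e_k;J)=\sum_{0\le j<J}\cP(e_1,\dots,e_k)\,\partial^jw.
\]
Given a grid $\Omega=B_1\times\dots\times B_k\subseteq\F^k$, substituting its points for $(u_1,\dots,u_k)$ defines a $\K$-linear map $F\mapsto F|_\Omega\in\K^\Omega$ on these spaces. This map commutes with $\partial$.

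The space $\cV(1,E,\dots,E;R)$ is spanned by $RE^{k-1}$ functions. We show that at least half of them remain independent on any suitable grid.

\begin{proposition}\label{prop:rank}
Let $k\ge2$ and $E\ge2k$ be integers. Put $\beta=500k^3E$ and $R=2^{k-1}\beta$, and suppose that $500k^3R\le t$. If $B_1,\dots,B_k\subseteq\F$ are pairwise disjoint sets of size $\beta$, then
\[
\dim_\K\cV(1,E,\dots,E;R)|_\Omega\ge\tfrac12RE^{k-1}.
\]
\end{proposition}

\subsection{Wronskians}
The first lemma is a special case of a bound of Guruswami and Kopparty \cite{GK}, which is also used in \cite{Coc}.

\begin{lemma}\label{lem:wronskian}
Let $\Phi\in\F[x,u]$ be nonzero, with $\deg_u\Phi<E$ and $\deg_x\Phi\le t$. Let $B\subseteq\F$ be finite, and suppose that $|B|,\mu\ge E$ and $(x-b)^\mu\mid\Phi(x,b)$ for all $b\in B$. Then $(|B|-E)(\mu-E)\le E\deg_x\Phi$.
\end{lemma}

\begin{proof}
The coefficients of $\Phi$, viewed as a polynomial in $u$, span a subspace $U\subseteq\F[x]$ of dimension at most $E$. Choose a basis of $U$ with distinct degrees, and let $W$ be its Wronskian. The degrees are distinct in $\F$, so their Vandermonde determinant is nonzero. Comparing leading terms gives $W\ne0$, and clearly $\deg W\le E\deg_x\Phi$.

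For at least $|B|-E$ elements $b\in B$, the polynomial $\Phi(x,b)\in U$ is nonzero. Passing to a basis that contains it changes $W$ by a nonzero constant, and shows that $(x-b)^{\mu-E}\mid W$. The lemma follows by counting zeros.
\end{proof}

\subsection{Differential operators at a singular point}
An \emph{operator of width $r$} is an expression $L=\sum_jc_j\partial^j$ whose coefficients $c_j\in\F[x]^r$ are row vectors. It sends a column vector $v$ of $r$ functions to the function $Lv=\sum_jc_j\cdot\partial^jv$. Its \emph{order} is the largest $j$ with $c_j\ne0$, and this $c_j$ is its \emph{leading coefficient}.

Let $z\in\F$ and let $S$ be a finite-dimensional $\F$-subspace of $\F[[x-z]]^r$. We define the \emph{defect} $\delta(S;z,n)\in[0,1]$ by requiring that the reduction of $S$ modulo $(x-z)^n$ have dimension $(1-\delta(S;z,n))rn$.

Classically, singular solutions of a differential equation force its leading coefficient to vanish. The next lemma is a quantitative form of this principle for vectors.

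\begin{lemma}\label{lem:local}
Let $1\le n\le q\le t$, let $b\in\F$, and let $S\subseteq\F[[x-b]]^r$ be a finite-dimensional subspace. For an operator $L=\sum_{\sigma=0}^qc_\sigma\partial^{q-\sigma}$ of width $r$, put
\[
\tau_b(L)=\bigl(c_\sigma\bmod(x-b)^{n-\sigma}\bigr)_{0\le\sigma<n}.
\]
As $L$ ranges over the operators of order at most $q$ that annihilate $(x-b)^{-t}S$, the vectors $\tau_b(L)$ form an $\F$-space of dimension at most $\delta(S;b,n)\,r\binom{n+1}2$.
\end{lemma}

\begin{proof}
Put $X=x-b$ and $\delta=\delta(S;b,n)$. For $j\ge0$, let $V_j\subseteq\F^r$ consist of the coefficients of $X^j$ in those elements of $S$ that are divisible by $X^j$. Then
\begin{equation}\label{eq:Vj}
\sum_{0\le j<n}(r-\dim V_j)=\delta rn.
\end{equation}
Write $c_\sigma=\sum_ic_{\sigma,i}X^i$, and call $\sigma+i$ the \emph{depth} of $c_{\sigma,i}$. Thus $\tau_b(L)$ records the coefficients of depth less than $n$.

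Fix $d<n$. Suppose that $L$ annihilates $X^{-t}S$ and that its coefficients of depth less than $d$ vanish. Let $j<n$ and $v\in V_j$, and apply $L$ to an element $X^{-t}(vX^j+\cdots)$ of $X^{-t}S$. Write $(y)_i=y(y-1)\cdots(y-i+1)$. The coefficient of $X^{j-t-q+d}$ in the result is
\[
0=\sum_{\sigma=0}^d(j-t)_{q-\sigma}\,c_{\sigma,d-\sigma}\cdot v=(j-t)_{q-d}\,P(j-t-q+d)\cdot v,
\]
where $P(y)=\sum_{\sigma=0}^d(y)_{d-\sigma}\,c_{\sigma,d-\sigma}$. The factors of $(j-t)_{q-d}$ are integers in $[-2t,-1]$, so they are nonzero in $\F$. Hence $P(j-t-q+d)\in V_j^\perp$ for every $j<n$.

The polynomial $P$ determines the coefficients of depth $d$. Since $\deg P\le d$, it is in turn determined by its values at any $d+1$ of the $n$ distinct points $j-t-q+d$. Choose the $d+1$ indices $j$ for which $\dim V_j$ is largest. By \eqref{eq:Vj}, the possible polynomials $P$ form a space of dimension at most $(d+1)\delta r$. Summing over $0\le d<n$ proves the lemma.
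\end{proof}

\subsection{Proof of Proposition~\ref{prop:rank}}
Set
\[
\gamma=\frac1{10k},\qquad m=100k^3,\qquad M=500k^3,
\]
so that $\beta=ME$ and $MR\le t$. For $1\le s\le k$ and $\nu=(b_1,\dots,b_s)\in B_1\times\dots\times B_s$, consider the column vector
\[
v_\nu=\Bigl(b_2^{i_2}\cdots b_s^{i_s}\prod_{l=1}^s(x-b_l)^{-t}\Bigr)_{0\le i_2,\dots,i_s<E}\in\K^{E^{s-1}}.
\]
Let $S_s$ be the $\F$-span of these vectors. For $z\in\F\setminus(B_1\cup\dots\cup B_s)$, put $\delta_s(z)=\delta(S_s;z,2^{s-1}\beta)$. We prove by induction on $s$ that
\begin{equation}\label{eq:induction}
\delta_s(z)>5(s-1)\gamma\ \text{ for fewer than $m$ points }z.
\end{equation}
This suffices. Indeed, for $s=k$ it provides a point $z$ with $\delta_k(z)<1/2$. Since $R\le t$, the factorials $j!$ with $j<R$ are invertible. So the matrix whose rows are $(\partial^jv_\nu)_{j<R}$, for $\nu\in\Omega$, has rank at least $RE^{k-1}/2$ at $x=z$, and therefore over $\K$. Its columns span $\cV(1,E,\dots,E;R)|_\Omega$.

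For $s=1$, the Taylor coefficients of $(x-b)^{-t}$ at $z$ are $\binom{-t}j(z-b)^{-t-j}$. The binomial coefficients are nonzero for $j<\beta$, so the Vandermonde determinant gives $\delta_1(z)=0$ for every $z$.

Now let $s\ge2$, assume \eqref{eq:induction} for $s-1$, and write
\[
n=2^{s-2}\beta,\qquad r=E^{s-2},\qquad\eta=5(s-1)\gamma.
\]
Suppose that $\delta_s(z)>\eta$ for all $z$ in a set $Z$ of size $m$. Define the integers
\[
h=2\gamma n,\qquad D=(1-\gamma)mh=mh-2kn,
\]
and note that $D\le mh=20k^2n$. We first turn the defects at the points of $Z$ into differential equations.

\begin{claim}\label{claim:global}
There are $\zeta\ge(\eta-2\gamma)rE$ operators $L_1,\dots,L_\zeta$ of width $rE$ that annihilate $S_s$, have order less than $2n$ and coefficients of degree less than $D$, and whose leading coefficients are linearly independent over $\K$.
\end{claim}

\begin{poc}
The operators of width $rE$ and order less than $2n-h$, with coefficients of degree less than $D$, form an $\F$-space of dimension $(1-\gamma)^2\cdot2n\cdot rE\cdot mh$. Let $\mathcal L$ be the subspace defined by
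\[
Lv\equiv0\pmod{(x-z)^h}\qquad(v\in S_s,\ z\in Z).
\]
The class of $Lv$ modulo $(x-z)^h$ depends only on $v$ modulo $(x-z)^{2n}$. So each $z\in Z$ imposes at most $h(1-\eta)\cdot2n\cdot rE$ linear conditions, and
\[
\dim\mathcal L\ge(\eta-2\gamma)\cdot2n\cdot rE\cdot mh.
\]
If $L\in\mathcal L$, then by \eqref{eq:degree} the function $\prod_{l\le s}(x-b_l)^{t+2n}\cdot Lv_\nu$ is a polynomial of degree less than $D+2kn=mh$. It has $mh$ zeros, counted with multiplicity. Hence $L$ annihilates $S_s$.

Let $\zeta$ be the dimension of the $\K$-span of the leading coefficients of the nonzero elements of $\mathcal L$. Projection to some $\zeta$ coordinates is injective on this span. Therefore its polynomial vectors of degree less than $D$ form an $\F$-space of dimension at most $\zeta D$. Filtering $\mathcal L$ by order gives $\dim\mathcal L\le2n\zeta D\le2n\zeta mh$, and the claim follows.
\end{poc}

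Next, we examine these equations at the points of $B_s$. Group the coordinates of $v_\nu$ according to the index $i_s$. Accordingly, regard a row vector $c\in\F[x]^{rE}$ as a vector $c(x,u)\in\F[x,u]^r$ of degree less than $E$ in $u$. Substituting $u=b$ in an operator $L$ of width $rE$ gives an operator $L[b]$ of width $r$, and
\[
Lv_{(\nu,b)}=L[b]\bigl((x-b)^{-t}v_\nu\bigr)\qquad(\nu\in B_1\times\dots\times B_{s-1},\ b\in B_s).
\]
Since the sets $B_i$ are disjoint, $S_{s-1}\subseteq\F[[x-b]]^r$ for $b\in B_s$. Thus, if $L$ annihilates $S_s$, then $L[b]$ annihilates $(x-b)^{-t}S_{s-1}$, and we are in the situation of Lemma~\ref{lem:local}.

Put $q=3n-1\le t$. For $0\le\sigma<n$, compose $L_i$ on the left with a power of $\partial$ to obtain an operator $L_{i,\sigma}$ of order $q-\sigma$. It annihilates $S_s$ and has the same leading coefficient as $L_i$. Let
\[
N_\sigma=(M-1)(n-\sigma-E)-D,
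\]
and consider the operators
\[
L=\sum_{i=1}^\zeta\sum_{\sigma=0}^{n-1}\varphi_{i,\sigma}L_{i,\sigma},\qquad\varphi_{i,\sigma}\in\F[x],\quad\deg\varphi_{i,\sigma}<N_\sigma,
\]
where $\varphi_{i,\sigma}=0$ if $N_\sigma\le0$.

\begin{claim}\label{claim:injective}
The $\F$-linear map $(\varphi_{i,\sigma})\mapsto(\tau_b(L[b]))_{b\in B_s}$ is injective.
\end{claim}

\begin{poc}
Suppose that a nonzero tuple lies in the kernel, and let $\sigma$ be least such that some $\varphi_{i,\sigma}$ is nonzero. Then $N_\sigma>0$, so $n-\sigma>E$. The leading coefficients of the $L_i$ are independent over $\K$, so the coefficient of $\partial^{q-\sigma}$ in $L$ has a nonzero coordinate $\Phi(x,u)$. We have $\deg_u\Phi<E$ and
\[
\deg_x\Phi<N_\sigma+D=(M-1)(n-\sigma-E)\le t.
\]
As $\tau_b(L[b])=0$, we have $(x-b)^{n-\sigma}\mid\Phi(x,b)$ for all $b\in B_s$. Since $\beta-E=(M-1)E$, Lemma~\ref{lem:wronskian} gives $\deg_x\Phi\ge(M-1)(n-\sigma-E)$, a contradiction.
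\end{poc}

Claim~\ref{claim:injective} and Lemma~\ref{lem:local} now imply that
\begin{equation}\label{eq:count}
\zeta\sum_{\sigma=0}^{n-1}N_\sigma\le r\binom{n+1}2\sum_{b\in B_s}\delta_{s-1}(b).
\end{equation}
Using $(M-1)E\le n$ and $D\le20k^2n$, we obtain
\[
\sum_{\sigma=0}^{n-1}N_\sigma=(M-1)\binom{n+1}2-n\bigl((M-1)E+D\bigr)\ge(M-3-40k^2)\binom{n+1}2\ge(1-\gamma)M\binom{n+1}2.
\]
Since $E\ge2k$, we have $m\le\gamma\beta$. The induction hypothesis therefore gives
\[
\sum_{b\in B_s}\delta_{s-1}(b)\le(\eta-5\gamma)\beta+m\le(\eta-4\gamma)\beta.
\]
Substituting these bounds and $\zeta\ge(\eta-2\gamma)rE$ into \eqref{eq:count} yields $(\eta-2\gamma)(1-\gamma)\le\eta-4\gamma$. This is false, because $\eta<1$ makes the left side at least $\eta-3\gamma$. This completes the induction.\hfill$\square$

\section{Proof of Theorem~\ref{thm:robust}}\label{sec:robust}

We keep the notation of Section~\ref{sec:rank}. The following lemma extends the saving found in \cite[Section 3.2]{Coc} to $k$ variables.

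\begin{lemma}\label{lem:growth}
We have
\[
\dim_\K\cV(e_1,\dots,e_k;J)\le e_1\cdots e_k\Bigl(1+J\sum_{i=1}^k\frac1{e_i}\Bigr).
\]
\end{lemma}

\begin{proof}
Let $j\ge1$. Differentiating the identity $\Pi\,\partial w=-t(\partial\Pi)w$ a total of $j-1$ times shows that $\Pi\,\partial^jw\in\cV(2,\dots,2;j)$. Hence
\[
\cP(e_1-1,\dots,e_k-1)\,\Pi\,\partial^jw\subseteq\cV(e_1,\dots,e_k;j).
\]
So adjoining $\cP(e_1,\dots,e_k)\partial^jw$ to $\cV(e_1,\dots,e_k;j)$ raises the dimension by at most $\prod e_i-\prod(e_i-1)\le(\prod e_i)\sum1/e_i$. Since $\cV(e_1,\dots,e_k;1)$ has dimension $\prod e_i$, the lemma follows.
\end{proof}

\subsection{A bound with free parameters}

\begin{proposition}\label{prop:core}
Let $k\ge2$ and $e\ge1$ be integers with $10^6\,2^kk^7e\le t$. Let $A,B\subseteq\F$ be disjoint finite sets with $|B|=4000k^5e$, and let $f\colon A\to\F^*$ and $g\colon B\to\F^*$. Suppose that, for each $a\in A$, the identity $(a-b)^t=f(a)g(b)$ fails for at most $e/2$ elements $b\in B$. Then
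\[
|A|\le504\cdot2^kk^6+\frac{t}{125\cdot2^kk^3e}.
\]
\end{proposition}

\begin{proof}
Put
\[
E=8ke,\qquad\beta=500k^3E,\qquad R=2^{k-1}\beta,\qquad J=R/8=250\cdot2^kk^4e.
\]
Then $|B|=k\beta$ and $500k^3R\le t$. Partition $B$ into sets $B_1,\dots,B_k$ of size $\beta$, and let $\Omega$ be their Cartesian product. Define $\Gamma\in\F^\Omega$ by $\Gamma(b_1,\dots,b_k)=\prod_ig(b_i)^{-1}$. Write $\cP=\cP(e,\dots,e)$ and $\cV=\cV(e,\dots,e;J)$. Since $e\le\beta$, the space $\Gamma\cdot\cP|_\Omega$ has dimension $e^k$.

\begin{claim}\label{claim:disjoint}
The spaces $\Gamma\cdot\cP|_\Omega$ and $\cV|_\Omega$ intersect trivially.
\end{claim}

\begin{poc}
Suppose that $F|_\Omega=\Gamma\cdot P|_\Omega\ne0$ with $F\in\cV$ and $P\in\cP$. Then $F\ne0$. It is a Laurent polynomial in $x-u_1$ over $\F(x,u_2,\dots,u_k)$, with exponents between $-t-J+1$ and $e-1-t$. So it has a pole along $u_1=x$, of some order $d$ with $1\le d<t+J$. For $0\le j<R-J$ we have $d+j\le2t$, and hence $\partial^jF$ has a pole of order exactly $d+j$. It follows that the functions
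\[
u_2^{i_2}\cdots u_k^{i_k}\,\partial^jF\qquad(0\le i_2,\dots,i_k<E-e,\quad0\le j<R-J)
\]
are linearly independent over $\K$. Their span $\mathcal W$ lies in $\cV^*=\cV(e,E,\dots,E;R)$, and
\[
\dim\mathcal W=(R-J)(E-e)^{k-1}\ge RE^{k-1}\Bigl(1-\frac JR-\frac{ke}E\Bigr).
\]
On the other hand, $\mathcal W|_\Omega\subseteq\Gamma\cdot\cP(e,E,\dots,E)|_\Omega$, since $\Gamma$ does not depend on $x$. So $\dim\mathcal W|_\Omega\le eE^{k-1}$. Bounding $\dim\cV^*$ by Lemma~\ref{lem:growth}, we get
\[
\dim\cV^*|_\Omega\le\dim\cV^*-\dim\mathcal W+eE^{k-1}\le RE^{k-1}\Bigl(\frac{2e}R+\frac JR+\frac{2ke}E\Bigr)<\frac12RE^{k-1}.
\]
As $\cV(1,E,\dots,E;R)\subseteq\cV^*$, this contradicts Proposition~\ref{prop:rank}.
\end{poc}

Let $\rho=\dim\cV|_\Omega$. By Lemma~\ref{lem:growth}, $\rho\le e^k(1+kJ/e)$. Form a matrix with rows indexed by $\Omega$ and with two kinds of columns. The first $\rho$ columns are a basis of $\cV|_\Omega$ consisting of vectors $(Q\,\partial^jw)|_\Omega$, where $Q\in\cP$ is a monomial and $j<J$. The last $e^k$ columns are the vectors $\Gamma\cdot Q|_\Omega$, where $Q$ runs over the monomials in $\cP$. By Claim~\ref{claim:disjoint}, some set $\Omega_0$ of $\rho+e^k$ rows gives a nonzero minor $\Delta\in\K$.

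Multiply the row indexed by $(b_1,\dots,b_k)$ by $\prod_i(x-b_i)^{t+J}$. By \eqref{eq:degree}, this turns $\Delta$ into a nonzero polynomial of degree at most $kJ\rho+k(t+J)e^k$. The multipliers do not vanish on $A$, so
\begin{equation}\label{eq:zeros}
\sum_{a\in A}\operatorname{ord}_a\Delta\le kJ\rho+k(t+J)e^k.
\end{equation}

\begin{claim}\label{claim:order}
For every $a\in A$, we have $\operatorname{ord}_a\Delta\ge Je^k/2$.
\end{claim}

\begin{poc}
Let $\mathcal O\subseteq\K$ be the local ring at $a$. Every entry of our matrix lies in $\mathcal O$. Let $\mathcal M$ be the $\mathcal O$-module generated by all the vectors $(Q\,\partial^jw)|_{\Omega_0}$, with $Q\in\cP$ a monomial and $j<J$. It is free of rank $\rho$ and contains the first $\rho$ columns of the minor. Replacing these columns by a basis of $\mathcal M$ cannot increase $\operatorname{ord}_a\Delta$, so we make this replacement.

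Let $X_i$ be the set of $b\in B_i$ with $(a-b)^t\ne f(a)g(b)$. Consider the polynomials $Q\in\cP$ with coefficients in $\F$ that are divisible by $\prod_i\prod_{b\in X_i}(u_i-b)$. Since $\sum_i|X_i|\le e/2$, they form an $\F$-space of dimension $\prod_i(e-|X_i|)\ge e^k/2$. For each such $Q$ we have
\[
\Gamma\cdot Q|_\Omega=f(a)^k\,(Q\,w|_{x=a})|_\Omega,
\]
because both sides vanish at any point whose $i$-th coordinate lies in $X_i$ for some $i$. Taylor's formula, valid since $J\le t$, then gives
\[
\Gamma\cdot Q|_\Omega\equiv f(a)^k\sum_{j<J}\frac{(a-x)^j}{j!}\,(Q\,\partial^jw)|_\Omega\pmod{(x-a)^J}.
\]
The restriction of the right side to $\Omega_0$ lies in $\mathcal M$. Now change basis over $\F$ in the last $e^k$ columns, and subtract $\mathcal O$-linear combinations of the first $\rho$ columns. This makes at least $e^k/2$ columns divisible by $(x-a)^J$, which proves the claim.
\end{poc}

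Combining Claim~\ref{claim:order} with \eqref{eq:zeros} and the bound for $\rho$, we obtain
\[
|A|\le4k+\frac{2k^2J}e+\frac{2kt}J.
\]
Substituting the value of $J$ completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:robust}}
Replace $B$ by $-B$, and call a pair $(a,b)$ \emph{exceptional} if $(a-b)^t\ne f(a)g(b)$. Let $C_0$ be sufficiently large, put $\varepsilon=1/(C_0\ell^5)$, and suppose that fewer than $\varepsilon|A||B|$ pairs are exceptional. Note that $\ell\ge1$.

We first observe that $t$ is large. Let $b,b'$ be two elements of $B$ lying in the fewest exceptional pairs. At least $(1-2\varepsilon)|A|$ elements of $A$ are roots of $g(b')(x-b)^t-g(b)(x-b')^t$. This polynomial is nonzero at $x=b$, so $t\ge|A|/2\ge C_0/2$.

Let $k$ be the least integer with $k\ge2$ and $2^k\ge3200k^2t/(|A||B|)$, and put
\[
e=\Bigl\lceil\frac{t}{10\cdot2^kk^3|A|}\Bigr\rceil.
\]
Then $k\ll\ell$. By minimality, either $k=2$ or $2^k<6400k^2t/(|A||B|)$. In both cases, \eqref{eq:sizes} and $t\ge C_0/2$ give, for large $C_0$,
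\begin{align}
16000k^5e&\le16000k^5+|B|/2\le|B|,\label{eq:c1}\\
10^6\,2^kk^7e&\le10^6\,2^kk^7+10^5k^4t/|A|\le t,\label{eq:c2}\\
504\cdot2^kk^6&\le|A|/8.\label{eq:c3}
\end{align}
Here \eqref{eq:c2} uses $|A||B|\ge C_0^2\ell^{10}$, and \eqref{eq:c3} uses $|A|^2|B|\ge C_0\ell^8t$. We also have $\varepsilon\le1/(16000k^5)$.

By \eqref{eq:c1} and averaging, there is a set $B'\subseteq B$ of size $4000k^5e\le|A|/4$ such that $A\times B'$ contains at most $\varepsilon|A||B'|$ exceptional pairs. At least half of the elements of $A$ lie in at most $2\varepsilon|B'|\le e/2$ of these pairs. Discarding those that belong to $B'$ leaves a set $A'$ of size at least $|A|/4$. By \eqref{eq:c2}, Proposition~\ref{prop:core} applies to $A'$ and $B'$. Together with \eqref{eq:c3} and the choice of $e$, it gives
\[
\frac{|A|}4\le\frac{|A|}8+\frac{10|A|}{125},
\]
a contradiction.\hfill$\square$

\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:char}}\label{sec:main}

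We begin with a form of Theorem~\ref{thm:robust} for few exceptions. Put $C_1=3^8C_0$.

\begin{lemma}\label{lem:few}
Let $t\ge2$ and $p>2t$. Let $A,B\subseteq\F_p$ satisfy $|A|\ge|B|\ge C_1(\log t)^5$, and let $f\colon A\to\F_p^*$. If $(a+b)^t=f(a)$ for all but at most $2|A|$ pairs $(a,b)\in A\times B$, then $|A|^2|B|\le C_1t(\log t)^8$.
\end{lemma}

\begin{proof}
We have $\ell\le\log(3+t)\le3\log t$. If the conclusion failed, then \eqref{eq:sizes} would hold. Theorem~\ref{thm:robust} would then give at least $|A||B|/(C_0\ell^5)\ge27|A|$ exceptions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $G$ is proper, $p>2t$. If $A+B\subseteq G\cup\{0\}$, then $(a+b)^t=1$ unless $b=-a$, and Lemma~\ref{lem:few} applies.

Suppose that $AB+\lambda\subseteq G\cup\{0\}$. Discarding at most one element from each set affects only the constant, so we may assume that $0\notin A$. Then
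\begin{equation}\label{eq:product}
(\lambda/a+b)^t=a^{-t}\qquad\text{whenever }ab+\lambda\in G.
\end{equation}
For each $a$, at most one $b$ has $ab+\lambda=0$. So Lemma~\ref{lem:few} applies to $\{\lambda/a:a\in A\}$ and $B$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:char}]
For $y\in\F_p^*$, we have $\chi(y)=\psi(y^t)$, where $\psi$ is an isomorphism from the group of $d$-th roots of unity in $\F_p$ to the corresponding group in $\mathbb C$. So, for a complex $d$-th root of unity $\xi$, the condition $\theta_a\phi_b\chi(a+b)=\xi$ has the form $(a+b)^t=f(a)g(b)$. By Theorem~\ref{thm:robust}, a proportion at least $1/(C_0\ell^5)$ of the terms in the sum differ from $\xi$.

Write the sum as $\Sigma=|\Sigma|z$ with $|z|=1$, and take $\xi$ nearest to $z$. Every term $y\ne\xi$, including $y=0$, satisfies $\operatorname{Re}(\bar zy)\le\cos(\pi/d)\le1-2/d^2$. Summing the real parts gives the result.
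\end{proof}

\section{Product sets and Diophantine tuples}\label{sec:apps}

For Theorem~\ref{thm:irred}, we need two standard estimates. Let $G$ be a subgroup of $\F_p^*$ of order $t$ and index $d$.
\begin{itemize}
\item If $t\le p^{2/3}$ and $c_0,c_1,c_2\in\F_p^*$, then $c_1y_1+c_2y_2=c_0$ has $O(t^{2/3})$ solutions with $y_1,y_2\in G$ (Garc\'ia and Voloch \cite{GV}).
\item If $c_1,\dots,c_j\in\F_p$ are distinct, then the number of $y\in\F_p$ for which each $y+c_i$ lies in a prescribed coset of $G$ is $p/d^j+O(j\sqrt p)$. This follows from Weil's bound \cite[Theorem 5.41]{LN}.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:irred}]
Suppose that $AB=(G-\lambda)\setminus\{0\}$ with $|A|\ge|B|\ge2$ and $t=|G|$ large. Then $0\notin A\cup B$ and $|A||B|\ge t-1$. Thus $\ell\le\log5$, and $|A|^2|B|\ge(t-1)^{3/2}\ge C_0\ell^8t$. Since \eqref{eq:product} holds for all pairs, Theorem~\ref{thm:robust} forces $|B|=O(1)$. Hence $|A|\gg t$.

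Take distinct $b,b'\in B$. Each $a\in A$ gives a different solution $(y_1,y_2)=(ab+\lambda,ab'+\lambda)$ in $G\times G$ of $b'y_1-by_2=\lambda(b'-b)$. By the first estimate, we must have $t>p^{2/3}$.

Put $j=|B|$. Since $a+\lambda/b\in b^{-1}G$ for all $a\in A$ and $b\in B$, the second estimate gives
\[
t-1\le j|A|\le\frac{j}{d^{j-1}}\,t+O(\sqrt p).
\]
As $j/d^{j-1}\le3/4$ unless $d=j=2$, we conclude that $G=\cR_p$ and $|B|=2$.

After rescaling, $B=\{1,c\}$ with $c\ne0,1$. Every nonzero $y\in G-\lambda$ lies in $A$ or in $cA$, so $cy$ or $y/c$ lies in $G-\lambda$. However, the second estimate provides a nonzero $y$ such that $y+\lambda$ is a nonzero square while $cy+\lambda$ and $y/c+\lambda$ are nonsquares. Indeed, the three linear forms have distinct roots unless $c=-1$, in which case the last two coincide. This is a contradiction.
\end{proof}

We end with the proof of Theorem~\ref{thm:dioph}. It follows the sieve strategy of \cite{KYY,Yip}, with Lemma~\ref{lem:few} as the local input. Gallagher's larger sieve \cite{Gal} states that, if a set of integers $A\subseteq[1,N]$ meets at most $\nu(p)$ residue classes modulo each prime $p$ in a finite set $\mathcal Q$, then
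\[
|A|\le\frac{\sum_{p\in\mathcal Q}\log p-\log N}{\sum_{p\in\mathcal Q}(\log p)/\nu(p)-\log N},
\]
provided that the denominator is positive.

\begin{proof}[Proof of Theorem~\ref{thm:dioph}]
Put $N=|n|^3$. By Dujella \cite{Duj02}, a set with property $D(n)$ has at most $21$ elements exceeding $N$. So it suffices to bound a set $A\subseteq[1,N]$ with this property.

Let $p\ge5$ be a prime not dividing $n$, let $t=(p-1)/2$, and let $A_p$ be the set of nonzero residues of $A$ modulo $p$. For $a,b\in A_p$, we have $(n/a+b)^t=a^{-t}$ unless $b=a$ or $b=-n/a$. By Lemma~\ref{lem:few}, $A$ meets $O(p^{1/3}(\log p)^{8/3})$ residue classes modulo $p$.

Let $Q=C_2(\log N)^{3/2}(\log\log N)^4$, where $C_2$ is a large constant, and let $\mathcal Q$ consist of the primes $5\le p\le Q$ not dividing $n$. The prime divisors of $n$ contribute at most $\log N$ to $\sum\log p$, so Chebyshev's bounds give $\sum_{p\in\mathcal Q}\log p\asymp Q$. Hence
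\[
\sum_{p\in\mathcal Q}\frac{\log p}{\nu(p)}\gg\frac{Q^{2/3}}{(\log Q)^{8/3}},
\]
and the left side is at least $2\log N$ when $C_2$ is large. The larger sieve gives $|A|\ll Q/\log N$, as required.
\end{proof}

\end{document}
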